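\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Hadwiger's conjecture for graphs with bounded clique number\\ and large chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Hadwiger's conjecture holds for triangle-free graphs, and more generally for $K_r$-free graphs, of sufficiently large chromatic number. In fact we determine the asymptotically optimal bound: for every fixed $r\ge3$, the maximum chromatic number of a $K_r$-free graph with no $K_t$ minor is $(1-2^{2-r}+o(1))t$. For triangle-free graphs this is $(\frac12+o(1))t$. We also determine exactly the maximum chromatic number of $K_r$-free graphs of given treewidth, solving a problem of Dvo\v{r}\'ak and Kawarabayashi.
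\end{abstract}

\section{Introduction}

Hadwiger conjectured in 1943 that every graph with no $K_t$ minor is $(t-1)$-colourable. Answering a question of Norin, Dvo\v{r}\'ak and Yepremyan~\cite{DY} proved that, for some $\varepsilon>0$ and all large $t$, every $n$-vertex triangle-free graph with no $K_t$ minor has an independent set of size $n/t^{1-\varepsilon}$. Buci\'c, Fox and Sudakov~\cite{BFS} extended this to $K_r$-free graphs. The stated motivation of~\cite{DY} was ultimately to prove or disprove Hadwiger's conjecture for triangle-free graphs. This problem has remained open (see~\cite{BFSSZ}). The best previous results are the following.

\begin{itemize}
\item K\"uhn and Osthus~\cite{KO} proved the conjecture, for large $t$, when a fixed \emph{bipartite} subgraph is forbidden.
\item Delcourt and Postle~\cite{DP} proved that $K_r$-free graphs with no $K_t$ minor are $Ct$-colourable for $t\ge t_0(r)$, where $C$ is a large constant. A linear bound is now known for all graphs, by Norin and Steiner~\cite{NS} (see also~\cite{OAlist}), and~\cite{200} gives the constant $200$.
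\item Brada\v{c}, Fox, Steiner, Sudakov and Zhang~\cite{BFSSZ} proved the conjecture, for large $t$, for triangle-free graphs of maximum degree at most $\exp(t^{1-\varepsilon})$.
\item Dvo\v{r}\'ak and Kawarabayashi~\cite{DK} constructed $K_r$-free graphs of treewidth at most $t-2$, and hence with no $K_t$ minor, whose chromatic number exceeds $(1-2^{2-r})(t-2)$. Thus the polynomial saving in~\cite{DY,BFS} does not carry over to colouring.
\end{itemize}

Counterexamples to the unrestricted conjecture, with independence number two, were recently announced~\cite{OA}. We show that the conjecture is true when the clique number is small compared with $t$, and that the construction in~\cite{DK} is asymptotically optimal.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ such that, for all integers $\omega\ge2$ and $t\ge 2^{C_0\omega^2}$, every $K_t$-minor-free graph $G$ with clique number at most $\omega$ satisfies
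\[
\chi(G)\le \bigl(1-2^{1-\omega}\bigr)t+t^{1-1/(25\omega)}<t .
\]
\end{theorem}

\begin{corollary}
Every graph $G$ with $\chi(G)\ge2^{C_0\omega(G)^2}$ has a $K_{\chi(G)}$ minor. In particular, for every graph $H$, Hadwiger's conjecture holds for all graphs of sufficiently large chromatic number with no $H$ subgraph. For fixed $r\ge3$, the maximum chromatic number of a $K_r$-free graph with no $K_t$ minor is $(1-2^{2-r}+o(1))t$.
\end{corollary}

The constant $C_0$ is large, and we do not settle the triangle-free case for the finitely many remaining values of $t$.

For treewidth we obtain an exact answer. Dvo\v{r}\'ak and Kawarabayashi~\cite{DK} proved the lower bound below and the case $\omega=2$, and posed the case $\omega\ge3$ as a problem.

\begin{theorem}\label{thm:tw}
For $k\ge0$ and $\omega\ge2$, the maximum chromatic number of a graph with treewidth at most $k$ and clique number at most $\omega$ is
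\[
\min\bigl\{k+1,\ \lceil(1-2^{1-\omega})(k+1)\rceil+1\bigr\}.
\]
\end{theorem}

The \emph{Hall ratio} $\rho(G)$ is the maximum of $|V(H)|/\alpha(H)$ over nonempty induced subgraphs $H$ of $G$. It is the parameter bounded in~\cite{DY,BFS}. Our main technical result converts such bounds into sharp colouring bounds.

\begin{theorem}\label{thm:tech}
Let $t\ge5$, $\omega\ge2$ and $\rho\ge1$ satisfy $\delta:=(\omega\rho\ln t/t)^{1/3}\le1$. Every $K_t$-minor-free graph $G$ with clique number at most $\omega$ and Hall ratio at most $\rho$ satisfies
\[
\chi(G)\le(1-2^{1-\omega})t+O(\delta t).
\]
\end{theorem}

\paragraph{Outline.}
Following~\cite{DK}, we colour on-line and maintain an invariant on the coloured boundary of each uncoloured component. Section~\ref{sec:menu} introduces a new invariant. Its key feature is that one short list of moves contains a safe move for every possible new vertex. Section~\ref{sec:dec} shows that a $K_t$-minor-free graph can be exposed in batches so that each boundary consists of about $t$ individual vertices and parts of boundedly many batches. Each batch either has polynomial size or is $7$-colourable. Section~\ref{sec:col} uses the short list of moves to colour a whole batch at the cost of only $O(\delta t)$ individual vertices. Section~\ref{sec:hall} bounds the Hall ratio uniformly in $\omega$. The one deep external input is the graph minor structure theorem with the polynomial bounds of Gorsky, Seweryn and Wiederrecht~\cite{GSW}, which was also used in~\cite{BFSSZ}.

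\paragraph{Notation.}
All implicit constants are absolute. For a vertex set $Y$, let $N(Y)$ be the set of vertices outside $Y$ with a neighbour in $Y$, and let $N[Y]=Y\cup N(Y)$. Connectivity and components of $Y$ refer to $G[Y]$. Inequalities between vectors are coordinatewise.

\section{The colouring invariant}\label{sec:menu}

In this section $G$ has clique number at most $\omega$, and $s=\omega-1\ge1$.

A \emph{configuration} over a finite set $\Omega$ of colours is a set $Q\subseteq V(G)$, together with a proper colouring $Q\to\Omega$ and a partition of $Q$ into \emph{blocks}, such that any two differently coloured vertices in the same block are adjacent. In particular, a block contains at most $\omega$ colours. A \emph{cell} is a nonempty intersection of a block with a colour class. The \emph{weight} of $Y\subseteq Q$ is
\[
\mu(Y)=\sum_{\text{cells }E}\min\{2,|Y\cap E|\}.
\]
Weight is monotone and subadditive, and $\mu(Y)\le|Y|$.

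A subset of $Q$ is \emph{$j$-feasible} if its vertices have distinct colours and it has at most $j$ vertices in each block. Let $f_j(Q)$ be the maximum size of a $j$-feasible set, so that $f_0(Q)=0$. Write $f(Q)=(f_1(Q),\dots,f_s(Q))$. We use three simple facts.
\begin{itemize}
\item Restricting a configuration to a subset does not increase $f$, and does not change the weight of any remaining set.
\item The union of configurations with disjoint vertex sets and disjoint colour sets is a configuration. Both $f$ and $\mu$ are additive over such unions.
\item The neighbours in $Q$ of a vertex $v\notin Q$ have at most $f_s(Q)$ colours. Indeed, choose one neighbour of each colour. Those in any one block form a clique with $v$, so the chosen set is $s$-feasible.
\end{itemize}

A \emph{move} is a pair $(K,a)$, where $K$ is a block or is empty, and $a\in\Omega$. It is \emph{legal} for $v\notin Q$ if $v$ is adjacent to every vertex of $K$ and has no neighbour of colour $a$ in $Q$. Let $I$ be a nonempty independent set of vertices for which $(K,a)$ is legal. To \emph{play} the move with $I$, give all of $I$ colour $a$ and add $I$ to $K$, creating a new block if $K=\emptyset$. The result is a configuration in which $I$ is a new cell and the old cells are unchanged. Thus $\mu(I)\le2$, and each $f_j$ increases by at most one.

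Form a bipartite multigraph whose nodes are the blocks and all the colours in $\Omega$. Each cell $E$ contributes $\min\{2,|E|\}$ edges between its block and its colour. We call the components of this multigraph \emph{pieces}. Each piece is a configuration over its own colours, and $Q$ is their union. An unused colour is a piece with no vertices. For a piece $Z$, let $p(Z)$ and $q(Z)$ be its numbers of blocks and colours. It has $\mu(Z)$ edges and is connected, so $p(Z)+q(Z)\le\mu(Z)+1$.

\begin{lemma}\label{lem:menu}
Let $Q$ be a configuration over $\Omega$, let $\sigma\ge1$, and let $u=(u_1,\dots,u_s)$ be an integer vector with $f(Q)\le u$. Put $u_0=0$, and suppose that
\[
2u_j-u_{j-1}\ge\mu(Q)+\sigma\quad(1\le j\le s),\qquad |\Omega|\ge u_s+\sigma .
\]
Let $L\ge(|\Omega|+\mu(Q))/\sigma$. Then there are a union of pieces, with vertex set $R$ and colour set $P$, and a list of at most $\omega L^2$ moves $(K,a)$ with $K\subseteq R$ and $a\in P$, such that:
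\begin{enumerate}
\item[(i)] $|P|+\mu(R)\le\omega L$;
\item[(ii)] for every $v\notin Q$, some move in the list is legal for $v$;
\item[(iii)] playing any one move in the list yields a configuration with $f\le u$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Critical pieces.} Let $Z$ be a piece and $1\le j\le s$. Deleting at most one vertex from each block turns a $j$-feasible set into a $(j-1)$-feasible set. Hence $f_j(Z)-f_{j-1}(Z)\le p(Z)$, and equality forces a maximum $j$-feasible set to have $j$ vertices in every block. Also $f_j(Z)\le q(Z)$. Therefore
\begin{equation}\label{eq:piece}
2f_j(Z)-f_{j-1}(Z)\le p(Z)+q(Z)\le\mu(Z)+1 .
\end{equation}
Call $Z$ \emph{$j$-critical} if equality holds throughout. Then $f_j(Z)=q(Z)=j\,p(Z)$, and so
\begin{equation}\label{eq:crit}
f_i(Z)=i\,p(Z)\ \text{ for }i\le j,\qquad f_i(Z)=q(Z)\ \text{ for }i\ge j .
\end{equation}
Moreover, the multigraph of a critical piece is a tree. Its cells are therefore singletons, and it contains exactly $p(Z)+q(Z)-1$ vertices of $G$. It cannot contain both $q(Z)$ neighbours and $p(Z)$ non-neighbours of a vertex $v\notin Q$. Consequently:
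\begin{quote}
$(*)$ If $v\notin Q$ has a neighbour in every colour of a critical piece $Z$, then $v$ is adjacent to every vertex of some block of $Z$.
\end{quote}

Let $j_1<\dots<j_m$ be the indices $j\in\{1,\dots,s\}$ with $f_j(Q)=u_j$; possibly $m=0$. For each such $j$, additivity gives
\[
\sum_Z\bigl(2f_j(Z)-f_{j-1}(Z)-\mu(Z)\bigr)\ge2u_j-u_{j-1}-\mu(Q)\ge\sigma .
\]
By~\eqref{eq:piece}, each summand is an integer at most $1$, so at least $\sigma$ pieces are $j$-critical. Since $\sum_Z(q(Z)+\mu(Z))\le\sigma L$, for each $h\le m$ we can choose a $j_h$-critical piece $Z_h$ with $q(Z_h)+\mu(Z_h)\le L$.

\emph{A piece with a spare colour.} Every piece satisfies $f_s(Z)\ge q(Z)-1$. To see this, root a spanning tree of its multigraph at a colour. For every other colour, choose a vertex of that colour in its parent block. Each block has at most $\omega-1=s$ children, so the chosen set is $s$-feasible. On the other hand,
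\[
\sum_Z\bigl(q(Z)-f_s(Z)\bigr)=|\Omega|-f_s(Q)\ge\sigma .
\]
So at least $\sigma$ pieces have $q(Z)>f_s(Z)$. Choose one of them, $Z_{m+1}$, with $q(Z_{m+1})+\mu(Z_{m+1})\le L$. No vertex outside $Q$ has a neighbour in every colour of $Z_{m+1}$.

\emph{The list.} Let $R$ and $P$ be the sets of vertices and colours of $Z_1,\dots,Z_{m+1}$. As $m+1\le\omega$, (i) holds. For $1\le h\le m+1$, list all moves $(K,a)$ in which $a$ is a colour of $Z_h$ and $K$ is a block of $Z_{h-1}$; for $h=1$, take $K=\emptyset$. There are at most $\omega L^2$ such moves.

Given $v\notin Q$, take the least $h$ such that $v$ has no neighbour in some colour $a$ of $Z_h$. If $h=1$, then $(\emptyset,a)$ is legal for $v$. Otherwise $(*)$ supplies a block $K$ of $Z_{h-1}$ for which $(K,a)$ is legal. This proves (ii).

For (iii), suppose that a listed move with index $h$ is played with a set $I$. Each $f_i$ increases by at most one, so it suffices to show that $f_i$ does not increase when $i=j_g$ for some $g\le m$. Consider an $i$-feasible set in the new configuration, and apply~\eqref{eq:crit}.
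\begin{itemize}
\item If $g\le h-1$, the set has at most $i\,p(Z_{h-1})=f_i(Z_{h-1})$ vertices in $Z_{h-1}\cup I$, because $I$ was added to a block of $Z_{h-1}$.
\item If $g\ge h$, the set has at most $q(Z_h)=f_i(Z_h)$ vertices in $Z_h\cup I$, because $I$ received a colour of $Z_h$.
\end{itemize}
In either case it has at most $f_i(Z)$ vertices in each other old piece $Z$. Its size is thus at most $f_i(Q)$.
\end{proof}

For an integer $k\ge0$, put $c_j(k)=\lceil(1-2^{-j})k\rceil$. Then $c_0(k)=0$, and the integer $2c_j(k)-c_{j-1}(k)$ exceeds $k-1$. Hence
\begin{equation}\label{eq:budget}
2c_j(k)-c_{j-1}(k)\ge k\qquad(j\ge1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
The upper bound $k+1$ is standard. For the other upper bound, let $u_j=c_j(k+1)$ and $|\Omega|=u_s+1$. Take a rooted tree-decomposition of width at most $k$ in which the root bag is empty and every other bag has at most one vertex outside its parent bag. Going down the tree, we give each bag a configuration over $\Omega$ with $f\le u$. First restrict the configuration of the parent bag to the common vertices. If there is a new vertex, this restriction has weight at most $k$. By~\eqref{eq:budget}, Lemma~\ref{lem:menu} with $\sigma=1$ then lets us add the new vertex. The colourings of the bags agree on common vertices, so $\chi(G)\le u_s+1$.

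By \cite[Theorem~2]{DK}, there is a $K_r$-free graph of treewidth at most $k$ and chromatic number at least $g(k,r)$, where $g(k,2)=g(0,r)=1$ and otherwise
\[
g(k,r)=\lceil(k+1)/2\rceil+g(\lfloor(k-1)/2\rfloor,r-1).
\]
By induction, $g(k,r)=k+2-\max\{1,\lfloor(k+1)/2^{r-2}\rfloor\}$. For $r=\omega+1$ this is the stated value.
\end{proof}

\section{Exposing a minor-free graph in batches}\label{sec:dec}

A graph $H$ is \emph{$h$-almost-embeddable} if, after deleting at most $h$ \emph{apex} vertices, it can be written as $H_0\cup H_1\cup\dots\cup H_m$ with $m\le h$, where:
\begin{itemize}
\item $H_0$ is embedded in a surface of Euler genus at most $h$, and the \emph{vortices} $H_1,\dots,H_m$ are pairwise vertex-disjoint;
\item there are $m$ disjoint closed discs in the surface, and the $i$th disc meets the drawing of $H_0$ precisely in $V(H_0)\cap V(H_i)$, which lies on its boundary;
\item $H_i$ has a path-decomposition with bags of size at most $h$, indexed by these boundary vertices in their order around the disc, in which each boundary vertex belongs to its own bag.
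\end{itemize}
The \emph{torso} at a node of a tree-decomposition is the graph induced by its bag, with edges added so that its intersection with each neighbouring bag is a clique. We use the structure theorem of Robertson and Seymour in the following quantitative form.

\begin{theorem}[Gorsky, Seweryn and Wiederrecht~\cite{GSW}]\label{thm:gsw}
For $t\ge5$ there is $h=t^{O(1)}$ such that every $K_t$-minor-free graph is obtained by clique-sums from $h$-almost-embeddable graphs. In particular, it has a tree-decomposition in which every torso is a subgraph of an $h$-almost-embeddable graph.
\end{theorem}

We need only the following property of the torsos. It passes to subgraphs.

\begin{lemma}\label{lem:torso}
Every $h$-almost-embeddable graph $H$ has a vertex set $W$ such that $H[W]$ is $7$-colourable and $H-W$ has treewidth $O(h^3)$.
\end{lemma}

\begin{proof}
Let $J$ be the set of all vertices in vortices. Repeatedly delete vertices of degree at most $6$ from $H_0-J$, and let $W$ be the set of deleted vertices. Then $H[W]=H_0[W]$ is $7$-colourable. If $n$ vertices survive, Euler's formula gives $7n/2\le3n+3h$, so $n\le6h$. There are at most $h$ apex vertices, so it remains to bound the treewidth of $H[J]$.

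Start with $H_0[J\cap V(H_0)]$. Inside each disc, add a path through its boundary vertices in order, and a new vertex adjacent to all of them. Each component of the resulting graph is dominated by at most $h$ vertices, so it has radius $O(h)$. A graph of Euler genus $g$ and radius $r$ has treewidth $O((g+1)r)$~\cite{Epp,DMW}. Thus our graph has a tree-decomposition of width $O(h^2)$. Delete the new vertices from it, and replace every boundary vertex by its vortex bag. Each vortex vertex belongs to the vortex bags of a subpath of one of the added paths. We therefore obtain a tree-decomposition of $H[J]$ of width $O(h^3)$.
\end{proof}

Fix a $K_t$-minor-free graph $G$ and a tree-decomposition $(T,(B_x))$ from Theorem~\ref{thm:gsw}, with torsos $G_x$. Add a root with an empty bag. Let $J_x$ be the intersection of $B_x$ with its parent bag, with $J_x=\emptyset$ at the root. Let $V_x$ be the union of the bags at $x$ and its descendants, minus $J_x$. Then $N(V_x)\subseteq J_x$, and $V_x$ is disjoint from the parent bag. The sets $V_x$ decrease down the tree and are disjoint for incomparable nodes.

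Apply Lemma~\ref{lem:torso} to each torso. As $J_x$ is a clique of $G_x$, the lemma also shows that $|J_x|\le t^{O(1)}$. Remove $J_x$ from the $7$-colourable part, and add it to every bag of a tree-decomposition of the other part. For some integer $w=t^{O(1)}$ we obtain, at each node $x$:
\begin{itemize}
\item a set $W_x\subseteq B_x\setminus J_x$ and a proper colouring of $G_x[W_x]$ by \emph{labels} $1,\dots,7$;
\item a tree-decomposition $(T_x,(A_y))$ of $G_x-W_x$ with $J_x\subseteq A_y$ and $|A_y|\le w$ for all $y\in V(T_x)$.
\end{itemize}
The sets $W_x$ are pairwise disjoint, so labels are unambiguous. Call a set of labelled vertices \emph{thin} if its labels are distinct. A thin set has at most seven vertices.

For every child $z$ of $x$, the clique $J_z\setminus W_x$ of $G_x-W_x$ lies in $A_y$ for some $y\in V(T_x)$. Join this $y$ to any node of $T_z$. This joins the trees $T_x$ into one tree $T^*$. The bags
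\[
B^*_y=A_y\cup W_x\qquad(y\in V(T_x))
\]
form a tree-decomposition of $G$, since both ends of each joining edge contain the corresponding set $J_z$.

Put $d=t+2w+20$ and $n_0=d^2w+1$. A pair $(C,W)$ of vertex sets is \emph{admissible} if $C$ is nonempty and connected, $|N(C)\setminus W|\le d$, and there is a node $x$ of $T$ with
\[
C\subseteq V_x\setminus W_x\qquad\text{and}\qquad W\subseteq W_x .
\]
For every component $C$ of $G$, the root shows that $(C,\emptyset)$ is admissible.

The next proof uses a contraction argument from~\cite{EKKOS}. Hitting connected sets by a few bags of a tree-decomposition is a standard device, used for related purposes in~\cite{DEMW,ISW}.

\begin{lemma}\label{lem:dec}
Let $(C,W)$ be admissible and put $X=N(C)\setminus W$. There is a nonempty set $S\subseteq C$ with $|S|\le n_0$ such that every component $D$ of $C\setminus S$ satisfies one of the following.
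\begin{enumerate}
\item[(a)] The pair $(D,W)$ is admissible, and $|N(D)\cap X|\le t-2$.
\item[(b)] The set $N(D)\cap W$ is thin. Moreover, there is a set $W'\subseteq D\cup S$, properly coloured by its labels, such that for every component $C'$ of $D\setminus W'$ the pair $(C',W')$ is admissible and $|N(C')\cap X|\le t-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ witness admissibility. Call a connected set $Y\subseteq C$ \emph{heavy} if $|N(Y)\cap X|\ge t-1$.

Suppose there are more than $\binom d2$ disjoint heavy sets. Go through them in turn, assigning to each a previously unassigned pair of its neighbours in $X$. As $|X|\le d$, this fails at some heavy set $Y$. Every pair in $N(Y)\cap X$ has then been assigned to its own earlier heavy set. Contract each of these sets into one member of its pair, and contract $Y$ to a vertex. This gives a $K_t$ minor, a contradiction.

The nodes of $T^*$ whose bags meet a given heavy set form a subtree. For subtrees of a tree, the packing number equals the hitting number. Hence the bags of at most $\binom d2$ nodes meet all heavy sets. Add one node of $T_x$, root $T^*$, and close this set of nodes under lowest common ancestors. The resulting set $M$ has at most $d^2$ nodes, and each component of $T^*-M$ has at most two neighbours in $M$. Choose any $v_0\in C$, and put
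\[
S=\{v_0\}\cup\Bigl(C\cap\bigcup_{y\in M}A_y\Bigr).
\]
Call a node $z$ of $T$ \emph{marked} if $T_z$ meets $M$. In particular, $x$ is marked.

Let $D$ be a component of $C\setminus S$. For marked $z$ we have $J_z\cap C\subseteq S$, so $D$ avoids $N(V_z)$. Thus either $D\subseteq V_z$ or $N[D]\cap V_z=\emptyset$. Let $x'$ be the deepest marked node with $D\subseteq V_{x'}$. We claim that
\begin{equation}\label{eq:thin}
D\cap W_z=\emptyset\ \text{ and }\ N(D)\cap W_z\text{ is thin, for every marked }z\ne x'.
\end{equation}
If $z$ is not an ancestor of $x'$, then $N[D]$ avoids $V_z\supseteq W_z$. Otherwise let $z'$ be the child of $z$ towards $x'$. Since $D\subseteq V_{z'}$, the set $D$ avoids $B_z$, and $N(D)\cap B_z\subseteq J_{z'}$. As $J_{z'}$ is a clique of $G_z$, \eqref{eq:thin} follows.

Let $C'$ be a component of $D\setminus W_{x'}$. By~\eqref{eq:thin}, it avoids $B^*_y$ for every $y\in M$. It is therefore not heavy:
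\begin{equation}\label{eq:old}
|N(C')\cap X|\le t-2 .
\end{equation}
Also, the nodes whose bags meet $C'$ lie in one component of $T^*-M$. A vertex of $N(C')\cap S$ other than $v_0$ belongs to a bag of this component and to a bag of $M$. Hence it belongs to the bag of one of the at most two neighbours of this component in $M$. By~\eqref{eq:thin}, each of these bags contains at most $w+7$ vertices of $N(C')\setminus W_{x'}$. Thus
\begin{equation}\label{eq:new}
|(N(C')\cap S)\setminus W_{x'}|\le2w+15 .
\end{equation}

Note that $N(D)\subseteq X\cup W\cup S$. If $x'=x$, then $W_{x'}$ avoids $C$, so $C'=D$, and \eqref{eq:old} and~\eqref{eq:new} give (a). If $x'\ne x$, then $N(D)\cap W$ is thin by~\eqref{eq:thin}. Put $W'=W_{x'}\cap(D\cup S)$. Every component $C'$ of $D\setminus W'$ lies in $V_{x'}\setminus W_{x'}$ and satisfies
\[
|N(C')\setminus W'|\le(t-2)+7+(2w+15)=d .
\]
This gives (b).
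\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:col}

Let $G,t,\omega,\rho,\delta$ be as in the theorem. Keep the notation of Section~\ref{sec:dec}, and let $s=\omega-1$. Put
\[
L=15/\delta,\qquad \sigma=\lceil7\omega\rho L^2\ln n_0\rceil,\qquad c_j=c_j(t+7\sigma),\qquad c=(c_1,\dots,c_s).
\]
We have $t\le n_0\le t^{O(1)}$ and $\omega\rho L^2\ln t=225\,\delta t$. Hence $\delta t\le\sigma=O(\delta t)$. Also $\sigma\ge7\omega L$. We will colour $G$ from a set $\Omega_0$ of
\[
c_s+2\sigma=(1-2^{1-\omega})t+O(\delta t)
\]
colours.

A \emph{reservation} is a pair $(P,b)$, where $P\subseteq\Omega_0$, $|P|\le\sigma$ and $b\in\{0,\dots,|P|\}^s$. A configuration $Q$ \emph{respects} $(P,b)$ if it is a configuration over $\Omega_0\setminus P$ and $f(Q)\le c-b$.

If $Q$ respects $(P,b)$ and $\mu(Q)\le t+4\sigma$, then Lemma~\ref{lem:menu} applies with $\Omega=\Omega_0\setminus P$, $u=c-b$, and our values of $\sigma$ and $L$. Indeed, \eqref{eq:budget} gives $2u_j-u_{j-1}\ge t+5\sigma$. Moreover $|\Omega|\ge c_s+\sigma\ge u_s+\sigma$, and $|\Omega|+\mu(Q)\le2t+13\sigma\le\sigma L$.

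We first show that a set of polynomial size can be added at a small cost in weight.

\begin{lemma}\label{lem:small}
Suppose $Q$ respects $(P,b)$ and $\mu(Q)\le t+2\sigma$. Let $S$ be a set of at most $n_0$ vertices outside $Q$. Then $Q$ extends to a configuration on $Q\cup S$ that respects $(P,b)$ and has $\mu(S)\le\sigma$. The weights of subsets of $Q$ are unchanged.
\end{lemma}

\begin{proof}
While the set $S'$ of uncoloured vertices of $S$ is nonempty, apply Lemma~\ref{lem:menu} to the current configuration. Some listed move is legal for at least $|S'|/(\omega L^2)$ vertices of $S'$. These contain an independent set of size at least $|S'|/(\omega\rho L^2)$. Play the move with this set. The new configuration respects $(P,b)$.

The process ends within $\lceil\omega\rho L^2\ln n_0\rceil\le\sigma/2$ rounds, and each round adds weight at most two. So the total weight never exceeds $t+3\sigma$, which justifies every application of Lemma~\ref{lem:menu}.
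\end{proof}

Next we colour a $7$-colourable set of arbitrary size. We cannot add all of it to the configuration. Instead we reserve colours and budget so that any one thin subset can be added later.

\begin{lemma}\label{lem:large}
Let $Q$ be a configuration over $\Omega_0$ with $f(Q)\le c$ and $\mu(Q)\le t+4\sigma$. Let $U$ be a set of vertices outside $Q$ that is properly coloured by its labels. Then there are a reservation $(P,b)$ and a proper extension of the colouring to $Q\cup U$, using only colours of $P$ on $U$, with the following properties. Let $R$ be the set of vertices of $Q$ with colours in $P$.
\begin{enumerate}
\item[(i)] The restriction to $Q\setminus R$ respects $(P,b)$.
\item[(ii)] For every thin $Y\subseteq U$, the coloured set $R\cup Y$ can be partitioned into blocks to form a configuration with $f\le b$ and weight at most $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
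We treat the labels $i=1,\dots,7$ in turn, starting with $Q_0=Q$. Before stage $i$, the configuration $Q_{i-1}$ is a restriction of $Q$ that respects the reservation $(\bigcup_{h<i}P_h,\ \sum_{h<i}b^h)$.

Apply Lemma~\ref{lem:menu} to $Q_{i-1}$ with $u=c-\sum_{h<i}b^h$. We obtain a list of moves and sets $R_i,P_i$ with $|P_i|+\mu(R_i)\le\omega L$. Define
\[
Q_i=Q_{i-1}\setminus R_i,\qquad b^i_j=\min\{|P_i|,\ u_j-f_j(Q_i)\}\quad(1\le j\le s).
\]
Since $7\omega L\le\sigma$, adding $(P_i,b^i)$ again gives a reservation, and $Q_i$ respects it. By additivity, $f(R_i)\le b^i$.

For each $v\in U$ with label $i$, choose a listed move that is legal for $v$, and give $v$ its colour. Playing this move with $\{v\}$ alone would produce the union of $Q_i$ and a configuration on $R_i\cup\{v\}$ over $P_i$. By Lemma~\ref{lem:menu}(iii) and additivity, the latter configuration has $f\le b^i$. Its weight is $\mu(R_i)+1\le\omega L$.

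Let $P=\bigcup_iP_i$ and $b=\sum_ib^i$. The sets $P_i$ are disjoint, and $R_i$ consists of all vertices of $Q$ with colours in $P_i$. Each label class is independent and the chosen moves are legal, so the colouring is proper. Since $Q\setminus R=Q_7$, (i) holds. For (ii), take the union over $i$ of the configurations on $R_i\cup\{v\}$, where $v$ is the vertex of $Y$ with label $i$. If there is no such vertex, use $R_i$ itself.
\end{proof}

Let $(C,W)$ be admissible. A proper colouring $N(C)\to\Omega_0$ is \emph{good for $(C,W)$} if there is a reservation $(P,b)$ with the following two properties. Here $F$ is the set of vertices of $N(C)$ with colours in $P$, and $Q=N(C)\setminus F$.
\begin{enumerate}
\item[(G1)] The coloured set $Q$ can be partitioned into blocks to form a configuration that respects $(P,b)$, with $\mu(Q)\le t+2\sigma$ and $\mu(Q\cap W)\le\sigma$.
\item[(G2)] Every $Y\subseteq F$ for which $Y\cap W$ is thin can be partitioned into blocks to form a configuration with $f(Y)\le b$ and $\mu(Y)\le\sigma$.
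\end{enumerate}
For a component $C$ of $G$, the empty colouring is good for $(C,\emptyset)$. The next lemma therefore proves Theorem~\ref{thm:tech}.

\begin{lemma}
If $(C,W)$ is admissible, then every colouring that is good for $(C,W)$ extends to a proper colouring $N[C]\to\Omega_0$.
\end{lemma}

\begin{proof}
We use induction on $|C|$. Take $P,b,F,Q$ as in the definition, and $X,S$ as in Lemma~\ref{lem:dec}. Extend the configuration from $Q$ to $Q\cup S$ by Lemma~\ref{lem:small}. No colour of $P$ is used on $S$, so $N(C)\cup S$ is properly coloured. It suffices to extend the colouring of $N(D)$ to $D$, separately for each component $D$ of $C\setminus S$. Recall that $N(D)\subseteq N(C)\cup S\subseteq X\cup W\cup S$.

\emph{Suppose $D$ satisfies Lemma~\ref{lem:dec}(a).} Keep the reservation, and restrict the configuration to $Q'=N(D)\cap(Q\cup S)$. Then
\[
\mu(Q')\le|N(D)\cap X|+\mu(Q\cap W)+\mu(S)\le t+2\sigma .
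\]
Also $Q'\cap W\subseteq Q\cap W$, since $S$ avoids $W$. Thus (G1) holds for $(D,W)$, and (G2) is inherited by $F\cap N(D)$. By induction, the colouring extends to $D$.

\emph{Suppose $D$ satisfies Lemma~\ref{lem:dec}(b), with the set $W'$.} We first release the old reservation. As $N(D)\cap W$ is thin, (G2) gives a configuration on $F\cap N(D)$ over $P$. Take its union with the restriction of $Q\cup S$ to $N(D)$, which uses no colour of $P$. This is a configuration on all of $N(D)$, with
\[
f(N(D))\le(c-b)+b=c,\qquad \mu(N(D))\le t+4\sigma,\qquad \mu(N(D)\cap S)\le\sigma .
\]
Apply Lemma~\ref{lem:large} to this configuration and $U=D\cap W'$. We obtain a colouring of $U$, a new reservation $(P',b')$, and the set $R$ of vertices of $N(D)$ with colours in $P'$.

Let $C'$ be a component of $D\setminus W'$. Then $N(C')\subseteq N(D)\cup U$. We check that $(P',b')$ makes the colouring of $N(C')$ good for $(C',W')$. The two parts of $N(C')$ are
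\[
F'=N(C')\cap(R\cup U)\qquad\text{and}\qquad Q'=N(C')\cap(N(D)\setminus R).
\]
By Lemma~\ref{lem:large}(i), $Q'$ respects $(P',b')$. Its weight satisfies
\[
\mu(Q')\le|N(C')\cap X|+|N(D)\cap W|+\mu(N(D)\cap S)\le(t-2)+7+\sigma\le t+2\sigma .
\]
Since $W'\subseteq D\cup S$, we have $Q'\cap W'\subseteq N(D)\cap S$, so $\mu(Q'\cap W')\le\sigma$. This proves (G1).

If $Y\subseteq F'$ and $Y\cap W'$ is thin, then $Y\cap U$ is thin and $Y\subseteq R\cup(Y\cap U)$. Restricting the configuration from Lemma~\ref{lem:large}(ii) to $Y$ proves (G2). By induction, the colouring extends to every $C'$, and hence to $D$.
\end{proof}

\section{The Hall ratio and the proof of Theorem~\ref{thm:main}}\label{sec:hall}

For fixed $\omega$, Theorem~\ref{thm:tech} and the results of~\cite{DY,BFS} already give $\chi(G)\le(1-2^{1-\omega}+o(1))t$. For the explicit range in Theorem~\ref{thm:main} we need a bound on the Hall ratio that is uniform in $\omega$. We prove one by the random star-contraction method of~\cite{KO,DY,BFS}.

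\begin{lemma}\label{lem:hall}
Let $D\ge1$. If $G$ has clique number at most $\omega$ and every minor of $G$ has average degree at most $D$, then $\rho(G)\le72D^{1-1/(8\omega)}$.
\end{lemma}

\begin{proof}
Put $\Delta=2D$, $a=\rho(G)/2$ and $K=\Delta/a$. By Tur\'an's theorem $\rho(G)\le D+1$, so $K\ge2$. Take an induced subgraph attaining $\rho(G)$ and delete its vertices of degree greater than $\Delta$. At least half of its vertices remain. Thus there is a nonempty induced subgraph $H$ of maximum degree at most $\Delta$ with $|V(H)|\ge a\,\alpha(H)$. Choose $H$ minimal, and work in $H$ from now on. Every independent set $I$ satisfies
\begin{equation}\label{eq:exp}
|N[I]|\ge a|I| .
\end{equation}
Otherwise $H'=H-N[I]$ would have more than $a(\alpha(H)-|I|)\ge a\,\alpha(H')$ vertices, contrary to minimality. In particular, all degrees are at least $a-1$.

Put $\ell=10^4K^3$, $\lambda=\Delta/\ell$ and $m=\lceil8K\ell^2\rceil\le10^9K^7$. It suffices to show that $m^\omega>a/8$. Indeed, this gives $\Delta<8Km^\omega\le(10^{10}K^8)^\omega$. Then $K\ge\Delta^{1/(8\omega)}/18$, and $\rho(G)=2\Delta/K$ satisfies the stated bound. Suppose instead that $m^\omega\le a/8$. Then $a\ge64\ell$, and $64\le\lambda<a-1$.

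\emph{Counting paths.} Let $Z$ be a set of at most $4\Delta\ell^2$ vertices. Say that $x$ is \emph{trapped} by $Z$ if $|N[x]\setminus Z|<a/2$. An independent set $I$ of $m$ trapped vertices would have $|N[I]|<|Z|+am/2\le am$, contrary to~\eqref{eq:exp}. By the Ramsey bound $R(\omega+1,m)\le\binom{m+\omega-1}{\omega}\le m^\omega$, at most $a/8$ vertices are trapped by $Z$.

For a vertex $v$, let $Z_v$ be the set of vertices joined to $v$ by more than $\lambda$ walks of length two, or by more than $\lambda^2$ walks of length three. Then $v\in Z_v$ and
\[
|Z_v|\le\Delta^2/\lambda+\Delta^3/\lambda^2\le2\Delta\ell^2 .
\]
Call a walk $vxyu$ \emph{light} if $y\notin Z_v$ and $u\notin Z_v\cup Z_x$. Every light walk is a path. At least $(a/4)^3$ light paths start at each vertex $v$. To see this, choose a neighbour $x$ of $v$ not trapped by $Z_v$. Then choose a neighbour $y\notin Z_v$ of $x$ not trapped by $Z_v\cup Z_x$. Finally choose a neighbour $u\notin Z_v\cup Z_x$ of $y$. Each step has at least $a/2-1-a/8\ge a/4$ choices.

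\emph{A random minor.} Make each vertex a \emph{centre} with probability $p=1/(10\ell)$, and select each ordered pair of adjacent vertices with probability $\theta=1/\lambda$, all independently. Say that $v$ \emph{claims} $x$ if $v$ is a centre and $(v,x)$ is selected. Contract each non-centre that is claimed by exactly one centre into that centre, and delete the other non-centres.

Call a light path $vxyu$ \emph{active} if $x$ is contracted into $v$ and $y$ into $u$. With probability $p^2\theta^2$, $v$ claims $x$ and $u$ claims $y$. Given this, each of $x,y$ is a centre or is claimed by another vertex with probability at most $p+\theta+\Delta p\theta<1/4$. Hence the path is active with probability at least $p^2\theta^2/2$.

Suppose there are $g\ge1$ light paths from $v$ to $u$, and let $Y$ count the active ones. Fix one of these $g$ paths, $vxyu$. By the definition of lightness, at most $\lambda$ of them have second vertex $x$, at most $\lambda$ have third vertex $y$, and $g\le\lambda^2$. Therefore
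\[
\mathbb E\,Y^2\le gp^2\theta^2\,(1+2\lambda\theta+\lambda^2\theta^2)=4gp^2\theta^2 .
\]
So $v$ and $u$ are adjacent vertices of the minor with probability at least
\[
\Pr(Y>0)\ge\frac{(\mathbb E\,Y)^2}{\mathbb E\,Y^2}\ge\frac{gp^2\theta^2}{16}.
\]
Summing over ordered pairs $(v,u)$, the expected degree sum of the minor is at least
\[
|V(H)|\Bigl(\frac a4\Bigr)^3\frac{p^2\theta^2}{16}=p|V(H)|\cdot\frac{10^4}{10240}\,\Delta>p|V(H)|\cdot D .
\]
Its expected number of vertices is $p|V(H)|$. Some outcome thus has average degree greater than $D$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the theorem of Kostochka~\cite{Kos} and Thomason~\cite{Tho}, every $K_t$-minor-free graph has average degree $O(t\sqrt{\ln t})$. By Lemma~\ref{lem:hall}, we may therefore take
\[
\rho=O\bigl(t^{1-1/(8\omega)}\sqrt{\ln t}\bigr)
\]
in Theorem~\ref{thm:tech}. Put $\tau=t^{1/\omega}\ge2^{C_0\omega}$. For $C_0\ge2$ we have $\omega\le\ln\tau$ and $\ln t\le(\ln\tau)^2$, so
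\[
\delta^3=\frac{\omega\rho\ln t}{t}=O\bigl(\tau^{-1/8}(\ln\tau)^4\bigr).
\]
If $C_0$, and hence $\tau$, is sufficiently large, then $\delta\le1$ and the error term in Theorem~\ref{thm:tech} is at most $t\tau^{-1/25}=t^{1-1/(25\omega)}$. For $C_0\ge25$ this is at most $2^{-\omega}t$, and so the bound in Theorem~\ref{thm:main} is at most $(1-2^{-\omega})t<t$.
\end{proof}

\end{document}
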